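\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\title[Sharp logarithmic condition for maximal rough singular integrals]
{The sharp logarithmic condition for maximal rough singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\in L^1(S^{d-1})$, $d\geq2$, have vanishing average. The
homogeneous singular integral $T_\Omega$ is bounded on $L^2$ when
\[
 \sup_{|\xi|=1}\int_{S^{d-1}}|\Omega(\theta)|\,
 \Phi\Bigl(\frac1{|\xi\cdot\theta|}\Bigr)\,d\theta<\infty
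\]
with $\Phi(t)=\log t$. We determine the corresponding function for the
maximal truncation $T_\Omega^\ast$. It is
\[
 \Phi(t)=\log t\,\log\log\log t\qquad(t\to\infty).
\]
This condition is sufficient, and the triple logarithm cannot be
replaced by a factor of slower growth. The theorem of Fan, Guo, and Pan
requires $\Phi(t)=\log^\beta t$ with $\beta>3/2$. We also construct a
kernel for which $T_\Omega$ is bounded on every $L^p$, $1<p<\infty$,
although the principal value integral of some continuous integrable
function diverges almost everywhere. The upper bound rests on a weighted
Rademacher--Menshov decomposition in the separation between kernel and
frequency scales, together with a martingale inequality that sums over
all frequency annuli without loss.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $d\geq2$, and let $\Omega\in L^1(S^{d-1})$ have vanishing average with
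respect to surface measure $d\theta$. For $0<\varepsilon<R<\infty$, put
\[
 T_\Omega^{\varepsilon,R}f(x)
 :=\int_{\varepsilon<|y|\leq R}\frac{\Omega(y/|y|)}{|y|^d}f(x-y)\,dy,
 \qquad
 T_\Omega^\ast f:=\sup_{0<\varepsilon<R<\infty}
 |T_\Omega^{\varepsilon,R}f|.
\]
The singular integral $T_\Omega$ is the limit of
$T_\Omega^{\varepsilon,R}$ on test functions as $\varepsilon\to0$ and
$R\to\infty$. When $\Omega$ is smooth, Cotlar's inequality transfers
$L^p$ bounds from $T_\Omega$ to $T_\Omega^\ast$, and hence gives the
almost everywhere existence of principal values. We study two questions
about rough kernels. Does boundedness of $T_\Omega$ still imply
boundedness of $T_\Omega^\ast$? If it does not, by how much must the
classical $L^2$ condition on $\Omega$ be strengthened?

The usual size conditions do not distinguish the two operators. Both are
bounded on $L^p$, $1<p<\infty$, if $\Omega$ is odd or belongs to
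$L\log L$, by Calder\'on and Zygmund \cite{CZ}, and also if
$\Omega\in H^1(S^{d-1})$; see \cite{FP}. Weiss and Zygmund \cite{WZ} gave
examples of divergence just below $L\log L$, but there $T_\Omega$ is itself
unbounded on $L^2$.

A gap appears for the conditions
\begin{equation}\label{eq:GS}
 \sup_{|\xi|=1}\int_{S^{d-1}}|\Omega(\theta)|
 \Bigl(\log\frac{e}{|\xi\cdot\theta|}\Bigr)^\beta\,d\theta<\infty .
\end{equation}
The formula for the symbol shows that $\beta=1$ suffices for the $L^2$
boundedness of $T_\Omega$. Grafakos and Stefanov \cite{GS}, using the method
of Duoandikoetxea and Rubio de Francia \cite{DR}, obtained $L^p$ bounds in
an interval around $p=2$ for $T_\Omega$ when $\beta>1$, and for
$T_\Omega^\ast$ when $\beta>2$. They left the sharpness of these results
open. Fan, Guo, and Pan \cite{FGP} enlarged both ranges. In particular,
they proved that $T_\Omega^\ast$ is bounded on $L^p$ if
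\[
 \beta>\frac32,\qquad \frac{2\beta-1}{2\beta-2}<p<2\beta-1 .
\]
To our knowledge, the restriction $\beta>3/2$ has not been removed in the
literature, even for $p=2$. The counterexamples in \cite{GHR,Honzik}
concern $T_\Omega$ on $L^p$ with $p\neq2$.

The exact answer on $L^2$ requires a scale finer than \eqref{eq:GS}. Call
$w:[1,\infty)\to[1,\infty)$ \emph{admissible} if it is nondecreasing and
$w(2s)\leq Cw(s)$ for all $s$. Set $\Lambda(t):=\log(e/|t|)$ and
\[
 [\Omega]_w:=\sup_{|\xi|=1}\int_{S^{d-1}}|\Omega(\theta)|\,
 \Lambda(\xi\cdot\theta)\,w\bigl(\Lambda(\xi\cdot\theta)\bigr)\,d\theta .
\]
We write $[\Omega]_1$ when $w\equiv1$, and we put
\[
 w_0(s):=\log(e+\log s).
\]

\begin{thm}\label{thm:main}
Let $d\geq2$.
\begin{enumerate}
\item If $\Omega$ has vanishing average and $[\Omega]_{w_0}<\infty$, then
\begin{equation}\label{eq:main}
 \|T_\Omega^\ast f\|_{L^2(\mathbb R^d)}
 \lesssim_d[\Omega]_{w_0}\|f\|_{L^2(\mathbb R^d)}.
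\end{equation}
For every $f\in L^2$, the integrals $T_\Omega^{\varepsilon,R}f$ converge
almost everywhere as $\varepsilon\to0$ and $R\to\infty$.
\item If $w$ is admissible and
$\liminf_{s\to\infty}w(s)/w_0(s)=0$, then there is an even $\Omega$ with
vanishing average such that $[\Omega]_w<\infty$ and $T_\Omega^\ast$ is
unbounded on $L^2(\mathbb R^d)$.
\end{enumerate}
\end{thm}

Part (2) answers the first question negatively on $L^2$. Our second theorem
shows that principal values may fail to exist even for continuous
functions, and that assuming $L^p$ bounds for all $p$ does not help. We
denote by $C_0$ the continuous functions vanishing at infinity.

\begin{thm}\label{thm:divergence}
Let $d\geq2$, and let $\Psi:[0,\infty)\to[0,\infty)$ be convex, with
$\Psi(0)=0$ and $\Psi(t)=o(t\log t)$ as $t\to\infty$. Consider the
following two properties.
\begin{enumerate}
\item $[\Omega]_1<\infty$.
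\item $\int\Psi(|\Omega|)\,d\theta<\infty$, and
$\sup_{\varepsilon<R}\|T_\Omega^{\varepsilon,R}\|_{L^p\to L^p}<\infty$ for
every $1<p<\infty$.
\end{enumerate}
For each of them, there are an even $\Omega\in L^1(S^{d-1})$ with vanishing
average having that property, and a function
$f\in L^1(\mathbb R^d)\cap C_0(\mathbb R^d)$, such that
\begin{equation}\label{eq:divergence}
 \limsup_{\varepsilon\to0}|T_\Omega^{\varepsilon,1}f(x)|=\infty
 \qquad\text{for almost every }x\in\mathbb R^d.
\end{equation}
\end{thm}

In the second case, $T_\Omega$ is bounded on all $L^p$, $1<p<\infty$, while
$T_\Omega^\ast$ is not of weak type $(p,p)$ for any $p$. By \cite{CZ}, the
condition on $\Psi$ cannot be relaxed to $\Psi(t)=O(t\log t)$.

For the original conditions \eqref{eq:GS} we obtain a complete answer on
$L^2$.

\begin{cor}\label{cor:GS}
Let $\beta\geq1$. Each of the following statements holds if and only if
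$\beta>1$.
\begin{enumerate}
\item $T_\Omega^\ast$ is bounded on $L^2$ for every $\Omega$ with vanishing
average satisfying \eqref{eq:GS}.
\item For every such $\Omega$ and every $f\in L^2$, the integrals
$T_\Omega^{\varepsilon,R}f$ converge almost everywhere as
$\varepsilon\to0$ and $R\to\infty$.
\end{enumerate}
\end{cor}

\begin{proof}
If $\beta>1$, then $w_0(s)\lesssim_\beta s^{\beta-1}$, and
Theorem~\ref{thm:main}(1) applies. If $\beta=1$, both statements fail by
Theorem~\ref{thm:divergence}(1).
\end{proof}

The weight $w_0$ is the exact threshold for the maximal inequality. On
the finer scale of admissible weights, we do not determine the threshold
for almost everywhere convergence alone.

Rademacher--Menshov arguments have been applied to maximal truncations by
Krause and Lacey \cite{KL} for oscillatory kernels, and by Lai \cite{Lai}
and Wu \cite{Wu} for weak-type and sparse bounds with rough kernels. In
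those works the operator is sorted by a separation of scales, and the
logarithmic loss is absorbed by exponential decay in the separation. We
also sort by separation, but no such decay is available here, and the loss
turns out to be real. Theorem~\ref{thm:main}(2) uses Karagulyan's sharp
bound for rearranged trigonometric sums \cite{Kar20}, which is based on an
example of Demeter \cite{Demeter}. The idea behind
Theorem~\ref{thm:divergence}(2), to place every pattern of signs in a
single multiplier, is due to Christ, Grafakos, Honz\'ik, and Seeger
\cite{CGHS}, who used it for dilates of Mikhlin multipliers.

\medskip
\noindent\textit{Outline of the proof.}
A kernel piece at scale $2^m$ acts on frequencies of size $2^{-a}$ with
separation $m-a$. The separations up to $s$ form about $\log s$ dyadic
blocks. A Rademacher--Menshov decomposition of these blocks costs
$\log\log s$, which accounts for $w_0$. The main difficulty is that all
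frequency annuli contribute to each truncation. We choose the blocks so
that, as one passes to higher frequencies, the sets of truncation
parameters that are treated together can merge but never split. For such
families there is a maximal inequality with an absolute constant.

For the counterexamples, we concentrate $\Omega$ near finitely many
directions, at widely separated angular scales. The truncation radius then
switches prescribed frequencies off in a prescribed order, or changes
their signs. A category argument turns these finite examples into
\eqref{eq:divergence}.

Section~\ref{sec:prelim} contains the Fourier estimates, the martingale
inequality, and the facts about trigonometric sums that we need.
Section~\ref{sec:upper} proves Theorem~\ref{thm:main}(1).
Section~\ref{sec:lower} proves Theorem~\ref{thm:main}(2) and
Theorem~\ref{thm:divergence}.

\section{Preliminaries}\label{sec:prelim}

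\subsection{Notation and Fourier estimates}

Implicit constants may depend on $d$; any other dependence is shown by a
subscript. We write $\mathrm e(t):=e^{2\pi it}$,
$\widehat f(\xi):=\int f(x)\mathrm e(-x\cdot\xi)\,dx$, and
$\xi':=\xi/|\xi|$. For $a,m\in\mathbb Z$, let
\[
 \mathcal A_a:=\{2^{-a}\leq|\xi|<2^{1-a}\},
 \qquad
 K_m(y):=\frac{\Omega(y')}{|y|^d}\mathbf 1_{\{2^m<|y|\leq2^{m+1}\}}.
\]
The cancellation of $\Omega$ and a radial integration by parts give,
respectively,
\begin{equation}\label{eq:Fourier}
 |\widehat K_m(\xi)|\lesssim2^m|\xi|\,\|\Omega\|_1,
 \qquad
 |\widehat K_m(\xi)|\lesssim
 \int|\Omega(\theta)|\min\Bigl\{1,\frac1{2^m|\xi\cdot\theta|}\Bigr\}\,d\theta .
\end{equation}
For integers $\ell\geq0$, define
\[
 \gamma_\ell(\xi):=2^\ell\int|\Omega(\theta)|
 \min\Bigl\{1,\frac{2^{-2^\ell}}{|\xi'\cdot\theta|}\Bigr\}\,d\theta .
\]
Then
\begin{equation}\label{eq:gamma}
 |\widehat K_m(\xi)|\lesssim2^{-\ell}\gamma_\ell(\xi)
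 \qquad\text{if }\xi\in\mathcal A_a\text{ and }m\geq a+2^\ell .
\end{equation}
Moreover,
\begin{equation}\label{eq:gamma-sum}
 \sup_{\xi\neq0}\sum_{\ell\geq0}\log(2+\ell)\,\gamma_\ell(\xi)
 \lesssim[\Omega]_{w_0}.
\end{equation}
Indeed, if $|\xi'\cdot\theta|=2^{-t}$, then
\[
 \sum_{\ell\geq0}\log(2+\ell)\,2^\ell\min\{1,2^{t-2^\ell}\}
 \lesssim(1+t)\,w_0(1+t).
\]
To see this, sum the terms with $2^\ell\leq2(1+t)$ geometrically, and use
$t-2^\ell\leq-2^{\ell-1}$ for the others.

\subsection{A maximal inequality for merging families}

\begin{defn}
For each $a\in\mathbb Z$, let $\mathcal P_a$ be a collection of pairwise
disjoint nonempty subsets of $\mathbb Z$. We say that
$(\mathcal P_a)_{a\in\mathbb Z}$ is \emph{merging} if
\[
 b>a,\quad I'\in\mathcal P_b,\quad I\in\mathcal P_a,\quad
 I'\cap I\neq\emptyset
 \quad\Longrightarrow\quad I'\subseteq I .
\]
\end{defn}

\begin{lem}\label{lem:merging}
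Let $(\mathcal P_a)$ be merging. For $I\in\mathcal P_a$, let
$h_{a,I}\in L^2(\mathbb R^d)$ have Fourier transform vanishing outside
$\mathcal A_a$. If only finitely many $h_{a,I}$ are nonzero, then
\[
 \Bigl\|\sup_{n\in\mathbb Z}\Bigl|\sum_a\sum_{I\in\mathcal P_a}
 \mathbf 1_I(n)\,h_{a,I}\Bigr|\Bigr\|_2^2
 \lesssim\sum_a\sum_{I\in\mathcal P_a}\|h_{a,I}\|_2^2 .
\]
\end{lem}

\begin{proof}
Let $E_k$ be the operator of averaging over dyadic cubes of side $2^k$, and
let $\Delta_k:=E_k-E_{k+1}$. We use the standard comparison
\begin{equation}\label{eq:comparison}
 \|\Delta_{a+r}h\|_2\lesssim2^{-|r|/2}\|h\|_2,\qquad r\in\mathbb Z,
\end{equation}
valid when $\widehat h$ vanishes outside $\mathcal A_a$; compare
\cite{JSW}. For $r\leq0$, the Poincar\'e inequality gives
$\|\Delta_{a+r}h\|_2\lesssim2^{a+r}\|\nabla h\|_2\lesssim2^r\|h\|_2$. For
$r>0$, write $h=\psi_a*h$, where $\psi_a=2^{-ad}\psi(2^{-a}\cdot)$ and
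$\psi$ is a fixed Schwartz function of integral zero. The operator
$g\mapsto E_{a+r}(\psi_a*g)$ has kernel
$k(x,y)=|Q|^{-1}\int_Q\psi_a(z-y)\,dz$, where $Q$ is the dyadic cube of side
$2^{a+r}$ containing $x$. We have $\int|k(x,y)|\,dx\leq\|\psi\|_1$ and
\[
 \int|k(x,y)|\,dy
 \leq\int|\psi_a(z)|\frac{|Q\,\triangle\,(Q-z)|}{|Q|}\,dz\lesssim2^{-r}.
\]
Schur's test gives $\|E_{a+r}h\|_2\lesssim2^{-r/2}\|h\|_2$, which completes
the proof of \eqref{eq:comparison}.

Call $(a,I)$ a node if $h_{a,I}\neq0$, and write $(b,I')\prec(a,I)$ if $b>a$
and $I'\subseteq I$. Two distinct nodes whose sets intersect are
comparable. The nodes therefore form a finite forest, whose roots are the
maximal nodes. For fixed $n$, the nodes $(a,I)$ with $n\in I$, if there are
any, form a path ending at a root.

Fix $r$. For $\nu=(a,I)$, put
$d_\nu:=\operatorname{Re}\Delta_{a+r}h_{a,I}$. Starting from the leaves,
define
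\[
 V_\nu:=d_\nu+W_\nu,\qquad
 W_\nu:=\max\bigl(\{0\}\cup\{V_\mu:\mu\text{ is a child of }\nu\}\bigr).
\]
By induction, $W_\nu$ belongs to $L^2$ and is constant on dyadic cubes of
side $2^{a+r+1}$. It is thus orthogonal to $d_\nu$, and
\[
 \|V_\nu\|_2^2=\|d_\nu\|_2^2+\|W_\nu\|_2^2
 \leq\|d_\nu\|_2^2+\sum_{\mu\text{ child of }\nu}\|V_\mu\|_2^2 .
\]
The sum of the $d_\mu$ along any path ending at $\nu$ from below is at most
$V_\nu$. Consequently,
\[
 \Bigl\|\sup_n\Bigl(\sum_{(a,I)}\mathbf 1_I(n)\,d_{(a,I)}\Bigr)_+\Bigr\|_2^2
 \leq\sum_{\nu\text{ root}}\|V_\nu\|_2^2\leq\sum_\nu\|d_\nu\|_2^2 .
\]
The same argument applies to $-d_\nu$ and to the imaginary parts. Since
$h_{a,I}=\sum_r\Delta_{a+r}h_{a,I}$ in $L^2$, the lemma follows by taking
square roots, using \eqref{eq:comparison}, and summing in $r$.
\end{proof}

\subsection{Rearranged trigonometric sums}

We need two lower bounds. The first is quantitative.

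\begin{thm}[{\cite[Theorem~1.1]{Kar20}}]\label{thm:Kar}
For every $N\geq2$, there are an ordering $k_1,\dots,k_N$ of
$\{1,\dots,N\}$ and coefficients with $\sum_j|c_j|^2=1$ such that
\[
 \Bigl\|\max_{1\leq n\leq N}\Bigl|\sum_{j\leq n}c_j\mathrm e(k_jt)\Bigr|
 \Bigr\|_{L^2[0,1]}\gtrsim\log N .
\]
\end{thm}

The second is a finite form of the classical divergence theorems of
Kolmogorov, Zahorski, Ul'yanov, and Olevskii; see \cite{KS}. We include the
usual tree construction, in a form close to that of \cite{Kar07}.

\begin{lem}\label{lem:tree}
For every $\kappa>1$, there are distinct integers $k_1,\dots,k_N$ and
coefficients $c_j$ such that $|\sum_{j\leq N}c_j\mathrm e(k_jt)|\leq1$ for
all $t$, while
\[
 \max_{n\leq N}\Bigl|\sum_{j\leq n}c_j\mathrm e(k_jt)\Bigr|>\kappa
\]
on a subset of $[0,1]$ of measure greater than $1-1/\kappa$.
\end{lem}

\begin{proof}
Let $m$ be a large integer, $K=m^4$, and $H=m^3$. Attach independent random
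signs $r_I$ to the dyadic intervals $I\subseteq[0,1)$ with $|I|>2^{-K}$.
Starting at $[0,1)$, make $K$ moves, passing from $I$ to its right half if
$r_I=1$ and to its left half otherwise. Stop as soon as the sum of the signs
used has modulus $H$. Let $d_I=r_I$ if a move is made from $I$, and $d_I=0$
otherwise. Then $d_I$ is $r_I$ times a function of the signs of the strict
ancestors of $I$, and $|\sum_Id_I|\leq H$.

Order the intervals by their midpoints. By Kolmogorov's inequality, the
level $H$ is never reached with probability at least $1-K/H^2=1-m^{-2}$. In
that case, the sum of $d_I$ over all $I$ whose midpoint is at most the left
endpoint of the final interval equals the number of moves to the right.
This partial sum exceeds $(K-H)/2=H(m-1)/2$.

Extend each $d_I$ multilinearly to variables $r_J\in[-1,1]$. The bound
$|\sum_Id_I|\leq H$ persists. Number the intervals by
$\nu(I)=1,2,\dots$, longer intervals first. Let $\rho$ be a Fej\'er mean of
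$s(t)=\operatorname{sgn}\sin2\pi t$, let $Q>2\deg\rho$ be even, and
substitute $r_I=\rho(Q^{\nu(I)}t)$. Since $\widehat\rho(0)=0$, every
frequency of the resulting polynomial $d_I(t)$ has the form
$\sum_{j\leq\nu(I)}q_jQ^j$, with $|q_j|\leq\deg\rho$ and $q_{\nu(I)}\neq0$.
These polynomials therefore have disjoint spectra.

The functions $s(Q^jt)$ are independent signs. If $\|\rho-s\|_2$ is small
enough in terms of $m$, replacing $s$ by $\rho$ changes all partial sums by
at most $H$, outside a set of measure $m^{-2}$. For large $m$, the
polynomial $H^{-1}\sum_Id_I(t)$, with its frequencies listed block by block,
has the required properties.
\end{proof}

\section{The maximal inequality}\label{sec:upper}

In this section we prove Theorem~\ref{thm:main}(1). We normalize
$[\Omega]_{w_0}=1$, so that $\|\Omega\|_1\leq1$. All intervals in this
section are intervals of integers. A dyadic interval is one of the form
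$[k2^j,(k+1)2^j)$ with $k\in\mathbb Z$ and $j\geq0$.

\subsection{Reduction to high frequencies}

The operator $f\mapsto\sup_m|K_m|*|f|$ is dominated by the integral,
against $|\Omega(\theta)|\,d\theta$, of the one-dimensional maximal operators
in the directions $\theta$. It is therefore bounded on $L^2$. Thus it
suffices to estimate
\[
 \sup_{n\in\mathbb Z}|U_n|,\qquad U_n:=\sum_{m>n}K_m*f .
\]
By monotone convergence, we may replace $K_m$ by zero for $|m|>m_0$, provided
the bounds do not depend on $m_0$. This preserves \eqref{eq:Fourier} and
\eqref{eq:gamma}. Define $f_a$ by
$\widehat f_a=\mathbf 1_{\mathcal A_a}\widehat f$. By density, we may also
assume that only finitely many $f_a$ are nonzero.

Let $Tg:=\sum_mK_m*g$. By \eqref{eq:Fourier}--\eqref{eq:gamma-sum}, we have
$\sum_m|\widehat K_m|\lesssim1$, so $T$ is bounded on $L^2$. Write
\[
 U_n=Tf-\sum_{a<n}Tf_a-\sum_{a\geq n}\sum_{m\leq n}K_m*f_a+H_n,
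 \qquad
 H_n:=\sum_{a<n}\sum_{m>n}K_m*f_a .
\]
The supremum of the second term is controlled by Lemma~\ref{lem:merging}
with $\mathcal P_a=\{(a,\infty)\}$. The multiplier of the third term is
$O\bigl(2^n|\xi|\mathbf 1_{\{2^n|\xi|<2\}}\bigr)$, which is square summable in
$n$, uniformly in $\xi$. It remains to show that
\begin{equation}\label{eq:high}
 \bigl\|\sup_n|H_n|\bigr\|_2\lesssim\|f\|_2 .
\end{equation}

\subsection{Blocks of scales}

For $a\in\mathbb Z$ and $\ell\geq0$, set
\[
 p_\ell(a):=2^\ell\bigl(\lceil2^{-\ell}a\rceil+1\bigr),
 \qquad
 B_\ell(a):=[p_\ell(a),p_{\ell+1}(a)).
\]
The integer $p_\ell(a)$ is a multiple of $2^\ell$, is nondecreasing in $a$,
and satisfies
\begin{equation}\label{eq:endpoints}
 a+2^\ell\leq p_\ell(a)<a+2^{\ell+1}.
\end{equation}
Each $B_\ell(a)$ consists of one or two dyadic intervals of length $2^\ell$,
and these blocks partition $(a,\infty)$. For $n>a$, let $\ell(a,n)$ be the
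index of the block containing $n$. The monotonicity of $p_\ell$ gives
\begin{equation}\label{eq:monotone}
 \ell(b,n)\leq\ell(a,n)\qquad\text{if }a<b<n .
\end{equation}
For a set $J$ of indices, put $B_J(a):=\bigcup_{\ell\in J}B_\ell(a)$. If
$J=[\alpha,\beta)$, then $B_J(a)=[p_\alpha(a),p_\beta(a))$. By
\eqref{eq:endpoints}, this interval meets at most two dyadic intervals of
length $2^\beta$. We call its nonempty intersections with them the
\emph{pieces} of $B_J(a)$.

\begin{lem}\label{lem:blocks}
The following families are merging.
\begin{enumerate}
\item For fixed $q\geq0$, the collections $\mathcal Q_a^q$ of all dyadic
intervals of length $2^{\ell-q}$ contained in $B_\ell(a)$, where $\ell$
ranges over the integers $\ell\geq q$.
\item For a fixed collection $\mathcal J$ of disjoint finite intervals in
$[0,\infty)$, the collections of all pieces of the sets $B_J(a)$,
$J\in\mathcal J$.
\end{enumerate}
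\end{lem}

\begin{proof}
Disjointness for fixed $a$ is clear. Let $b>a$, let $I'$ and $I$ belong to
the collections with indices $b$ and $a$, and let $n\in I'\cap I$. In case
(1), \eqref{eq:monotone} gives $|I'|\leq|I|$, and hence $I'\subseteq I$.

In case (2), write
\[
 I'=[p_{\alpha'}(b),p_{\beta'}(b))\cap D',
 \qquad
 I=[p_\alpha(a),p_\beta(a))\cap D,
\]
where $D'$ and $D$ are dyadic, of lengths $2^{\beta'}$ and $2^\beta$. By
\eqref{eq:monotone} and the disjointness of $\mathcal J$, either
$[\alpha',\beta')=[\alpha,\beta)$ or $\beta'\leq\alpha$. In both cases
$\beta'\leq\beta$, so $D'\subseteq D$. Since $p_\beta(a)$ is a multiple of
$|D'|$ exceeding $n$, we also have $D'\subset(-\infty,p_\beta(a))$.

It remains to check that $I'\subset[p_\alpha(a),\infty)$. If
$\alpha'=\alpha$, this follows from $p_\alpha(b)\geq p_\alpha(a)$. If
$\beta'\leq\alpha$, then $p_\alpha(a)$ is a multiple of $|D'|$ not exceeding
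$n$, so $D'\subset[p_\alpha(a),\infty)$.
\end{proof}

\subsection{A weighted Rademacher--Menshov decomposition}

For $E\subseteq\mathbb Z$, write
\[
 g_a[E]:=\sum_{m\in E}K_m*f_a,
 \qquad\text{so that}\qquad
 H_n=\sum_{a<n}g_a[(n,\infty)] .
\]
We split $(n,\infty)$ by binary decomposition, first inside the block
containing $n$ and then in the block index.

Let $I\in\mathcal Q_a^q$ be contained in $B_\ell(a)$. Let $\widetilde I$ be
the dyadic parent of $I$ if $q\geq1$, and let $\widetilde I=B_\ell(a)$ if
$q=0$. Denote by $I^+$ the part of $\widetilde I$ to the right of $I$. Then
$I^+\subseteq B_\ell(a)$ and $|I^+|\leq2^{\ell-q}$. For $n\in B_\ell(a)$, the
set $B_\ell(a)\cap(n,\infty)$ is the disjoint union of the sets $I^+$ with
$n\in I\in\mathcal Q_a^q$ and $0\leq q\leq\ell$.

Next, divide the block indices into the groups
\[
 G_i:=[2^i-1,2^{i+1}-1),\qquad i\geq0 .
\]
For $1\leq j\leq i$, let $\mathcal J_{i,j}$ be the partition of $G_i$
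obtained by $j$ successive bisections. If $J\in\mathcal J_{i,j}$ is a left
half, let $J^+$ be the corresponding right half. Otherwise let
$J^+=\emptyset$. For $\ell\in G_i$, the set $G_i\cap(\ell,\infty)$ is the
disjoint union of the sets $J^+$ with $\ell\in J\in\mathcal J_{i,j}$ and
$1\leq j\leq i$.

The number of bisections varies with the group. To treat all groups at
once, we use the identity
$\sum_{j=1}^iz_j=\int_0^1i\,z_{\lceil iu\rceil}\,du$. We obtain
\begin{equation}\label{eq:decomposition}
 H_n=X_n+\int_0^1Y_n^u\,du+\sum_{q\geq0}Z_n^q,
\end{equation}
where
\begin{align*}
 X_n&:=\sum_a\sum_{i\geq0}\mathbf 1_{B_{G_i}(a)}(n)
       \sum_{k>i}g_a[B_{G_k}(a)],\\
 Y_n^u&:=\sum_a\sum_{i\geq1}\ \sum_{J\in\mathcal J_{i,\lceil iu\rceil}}
       \mathbf 1_{B_J(a)}(n)\;i\,g_a[B_{J^+}(a)],\\
 Z_n^q&:=\sum_a\sum_{I\in\mathcal Q_a^q}\mathbf 1_I(n)\,g_a[I^+].
\end{align*}

\subsection{Completion of the proof}

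Set $\overline\gamma_i:=\sum_{\ell\in G_i}\gamma_\ell$. By
\eqref{eq:gamma-sum},
\begin{equation}\label{eq:groups}
 \sum_{i\geq0}(i+1)\,\overline\gamma_i(\xi)\lesssim1 .
\end{equation}
By \eqref{eq:gamma} and \eqref{eq:endpoints}, every $E\subseteq B_\ell(a)$
satisfies
\begin{equation}\label{eq:piece}
 \bigl|\widehat{g_a[E]}\bigr|
 \lesssim2^{-\ell}|E|\,\gamma_\ell\,|\widehat f_a|
 \lesssim\gamma_\ell\,|\widehat f_a| .
\end{equation}

Split each indicator in $X_n$ into the indicators of its at most two pieces.
Lemma~\ref{lem:blocks}(2), with $\mathcal J=\{G_i:i\geq0\}$, allows us to
apply Lemma~\ref{lem:merging}. With Plancherel's theorem,
\eqref{eq:piece}, and \eqref{eq:groups}, this gives
\[
 \bigl\|\sup_n|X_n|\bigr\|_2^2
 \lesssim\int\sum_i\Bigl(\sum_{k>i}\overline\gamma_k\Bigr)^2|\widehat f|^2
 \leq\int\Bigl(\sum_kk\,\overline\gamma_k\Bigr)^2|\widehat f|^2
 \lesssim\|f\|_2^2 .
\]

For fixed $0<u<1$, the intervals in
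$\bigcup_{i\geq1}\mathcal J_{i,\lceil iu\rceil}$ are disjoint, so the same
argument applies to $Y_n^u$. For each $i$, the sets $J^+$ that occur are
disjoint subsets of $G_i$. Hence
\[
 \bigl\|\sup_n|Y_n^u|\bigr\|_2^2
 \lesssim\int\sum_{i\geq1}i^2\sum_{J\in\mathcal J_{i,\lceil iu\rceil}}
 \Bigl(\sum_{\ell\in J^+}\gamma_\ell\Bigr)^2|\widehat f|^2
 \leq\int\sum_{i\geq1}(i\,\overline\gamma_i)^2|\widehat f|^2
 \lesssim\|f\|_2^2 .
\]

Finally, a block $B_\ell(a)$ contains at most $2^{q+1}$ members of
$\mathcal Q_a^q$. Lemmas~\ref{lem:blocks}(1) and~\ref{lem:merging}, and the
first inequality in \eqref{eq:piece}, yield
\[
 \bigl\|\sup_n|Z_n^q|\bigr\|_2^2
 \lesssim\int\sum_{\ell\geq q}2^q(2^{-q}\gamma_\ell)^2|\widehat f|^2
 \lesssim2^{-q}\|f\|_2^2 .
\]

Inserting these three estimates in \eqref{eq:decomposition} proves
\eqref{eq:high}, and hence \eqref{eq:main}. The truncated integrals converge
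everywhere for $f\in C_c^\infty$. Almost everywhere convergence for
$f\in L^2$ follows from \eqref{eq:main} by density. \qed

\section{Sharpness and divergence of principal values}\label{sec:lower}

\subsection{Kernels concentrated near one direction}

Let $\Omega$ be smooth and even. The multiplier of
$T_\Omega^{\varepsilon,R}$ is
\[
 m_\Omega^{\varepsilon,R}(\xi)
 =\int\Omega(\theta)\int_\varepsilon^R\cos(2\pi t\,\xi\cdot\theta)\,
 \frac{dt}t\,d\theta .
\]
Put
\[
 \mathcal L_\Omega(\xi):=\int\Omega(\theta)
 \log^+\frac1{|\xi\cdot\theta|}\,d\theta .
\]
Since $\int_s^\infty\cos(2\pi t)\,dt/t=\log^+(1/s)+O(1)$ for $s>0$, we have
$m_\Omega^{\varepsilon,R}(\xi)=\mathcal L_\Omega(\varepsilon\xi)
-\mathcal L_\Omega(R\xi)+O(\|\Omega\|_1)$. For $\xi\neq0$, the middle term
tends to zero as $R\to\infty$. Thus, given finitely many $\varepsilon>0$ and
$\xi\neq0$, all sufficiently large $R$ satisfy
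\begin{equation}\label{eq:multiplier}
 m_\Omega^{\varepsilon,R}(\xi)
 =\mathcal L_\Omega(\varepsilon\xi)+O(\|\Omega\|_1).
\end{equation}

For a unit vector $v$ and $L\geq0$, let $A=A_{v,L}$ be the linear map that
fixes $v$ and multiplies $v^\perp$ by $e^{-L}$. Then
\begin{equation}\label{eq:A}
 \max\{|\xi\cdot v|,e^{-L}|\xi|\}\leq|A\xi|\leq|\xi|,
 \qquad
 |A\xi|=e^{-L}|\xi|\quad\text{if }\xi\perp v .
\end{equation}
Let $\zeta$ be uniformly distributed on $S^{d-1}$. The density of
$A\zeta/|A\zeta|$ is
\[
 \omega_{v,L}(\theta):=|S^{d-1}|^{-1}e^{(d-1)L}|A^{-1}\theta|^{-d}.
\]
This function is smooth and even, has integral one, and is $O(e^{dL})$. For
$L=0$ it is a constant, which we denote by $\omega_0$.

\begin{lem}\label{lem:bump}
Let $\omega=\omega_{v,L}$ and $A=A_{v,L}$. For $\xi\neq0$,
\begin{align}
 \mathcal L_\omega(\xi)&=\log^+\frac1{|A\xi|}+O(1),\label{eq:bump1}\\
 \int\omega(\theta)\log\frac1{|\xi\cdot\theta|}\,d\theta
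 &=\log\frac1{|A\xi|}+C_L,\label{eq:bump2}
\end{align}
where $C_L$ is independent of $\xi$ and $|C_L|\lesssim1$. If $|\xi|=1$ and
$w$ is admissible, then
\begin{equation}\label{eq:bump3}
 \int\omega(\theta)\,\Lambda(\xi\cdot\theta)\,
 w\bigl(\Lambda(\xi\cdot\theta)\bigr)\,d\theta
 \lesssim_ww(1+L)\Bigl(1+\log\frac1{|A\xi|}\Bigr).
\end{equation}
\end{lem}

\begin{proof}
Let $\theta=A\zeta/|A\zeta|$ and $u=A\xi/|A\xi|$. Since $A$ is symmetric,
\[
 \log\frac1{|\xi\cdot\theta|}=\log\frac1{|A\xi|}+Y,
 \qquad Y:=\log|A\zeta|-\log|u\cdot\zeta| .
\]
By \eqref{eq:A}, $|Y|\leq-\log|v\cdot\zeta|-\log|u\cdot\zeta|$. Hence each
moment of $|Y|$ is bounded uniformly in $v$, $L$, and $\xi$. By rotation
invariance, $\mathbb EY$ does not depend on $\xi$. This proves
\eqref{eq:bump1} and \eqref{eq:bump2}.

If $|\xi|=1$, then $t:=\log(1/|A\xi|)$ lies in $[0,L]$, and
$\Lambda(\xi\cdot\theta)\leq(1+t)(1+|Y|)$. Admissibility gives
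$w(\lambda s)\lesssim_w\lambda^{C_w}w(s)$ for $\lambda\geq1$, and
\eqref{eq:bump3} follows.
\end{proof}

\subsection{Realizing an arbitrary order of summation}

\begin{prop}\label{prop:order}
Let $\Gamma\geq D\geq2$, and let $k_1,\dots,k_N$ be distinct integers in
$[-D,D]$. There are a smooth even $\Omega$ with vanishing average and radii
$\varepsilon_1,\dots,\varepsilon_N<R$ such that
\begin{equation}\label{eq:order-norm}
 [\Omega]_w\lesssim_ww(\Gamma^{2N})
\end{equation}
for every admissible $w$, and such that every
$g(x)=\mathrm e(x_1)\sum_{j\leq N}c_j\mathrm e(k_jx_2)$ satisfies
\begin{equation}\label{eq:order-sum}
 \Bigl|T_\Omega^{\varepsilon_n,R}g(x)
 -\mathrm e(x_1)\sum_{j\leq n}c_j\mathrm e(k_jx_2)\Bigr|
 \lesssim\frac1\Gamma\sum_{j\leq N}|c_j|,\qquad1\leq n\leq N .
\end{equation}
\end{prop}

\begin{proof}
Let $\xi_j:=(1,k_j,0,\dots,0)$, and let $v_j$ be the unit vector in the
direction of
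\[
 \widetilde v_j:=(-k_j,1,k_j^2,\dots,k_j^{d-1});
\]
for $d=2$ this means $(-k_j,1)$. Then $|\widetilde v_j|\lesssim D^{d-1}$ and
$\xi_i\cdot\widetilde v_j=k_i-k_j$. Define
\[
 L_j:=\Gamma^{2(N+1-j)},\qquad
 \varepsilon_n:=\exp(L_n/\Gamma),\qquad
 \Omega:=\sum_{j=1}^N\frac{\omega_{v_j,L_j}-\omega_0}{L_j}.
\]
Note that $\|\Omega\|_1\leq2\sum_jL_j^{-1}\lesssim\Gamma^{-2}$.

Fix a unit vector $\xi$. We have $\xi\cdot\widetilde v_j=P(k_j)$, where $P$
is a polynomial of degree less than $d$ whose coefficient vector has length
one. By Lagrange interpolation, among any $d$ distinct integers in $[-D,D]$
there is one at which $|P|\gtrsim D^{1-d}$. Therefore
$|\xi\cdot v_j|\gtrsim D^{-2d}$ for all but at most $d-1$ indices $j$. By
\eqref{eq:A}, the quantity $\log(1/|A_{v_j,L_j}\xi|)$ is at most $L_j$ for
the exceptional indices, and is $O(\log D)$ for the others. Thus
\eqref{eq:bump3} gives
\[
 [\Omega]_w\lesssim_ww(\Gamma^{2N})\bigl(1+\Gamma^{-2}\log D\bigr),
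\]
which proves \eqref{eq:order-norm}.

Now evaluate $\mathcal L_\Omega(\varepsilon_n\xi_i)$ using
\eqref{eq:bump1}. Since $\varepsilon_n\geq1$ and
$|\xi_i\cdot v_j|\gtrsim D^{1-d}$ for $j\neq i$, these indices and the terms
containing $\omega_0$ contribute $O(\Gamma^{-2}\log D)$ in total. Since
$\xi_i\perp v_i$, we get
\[
 \mathcal L_\Omega(\varepsilon_n\xi_i)
 =\Bigl(1-\frac{L_n}{\Gamma L_i}-\frac{\log|\xi_i|}{L_i}\Bigr)_+
  +O(\Gamma^{-1})
 =\mathbf 1_{\{i\leq n\}}+O(\Gamma^{-1}).
\]
Here we used $L_n\leq L_i$ for $i\leq n$, and $L_n\geq\Gamma^2L_i$ for
$i>n$. With \eqref{eq:multiplier}, this proves \eqref{eq:order-sum} for
large $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
The even kernels with vanishing average and $[\Omega]_w<\infty$ form a
Banach space with norm $[\cdot]_w$. Suppose that $T_\Omega^\ast$ is bounded
on $L^2$ for each of its elements. For $\|f\|_2\leq1$ and a finite set of
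pairs $(\varepsilon,R)$, the seminorm
$\Omega\mapsto\|\max|T_\Omega^{\varepsilon,R}f|\|_2$ is continuous on this
space. The uniform boundedness principle gives
\[
 \|T_\Omega^\ast\|_{L^2\to L^2}\lesssim_w[\Omega]_w .
\]

Apply Proposition~\ref{prop:order}, with $\Gamma=D=N$, to the data of
Theorem~\ref{thm:Kar}. The error in \eqref{eq:order-sum} is $O(N^{-1/2})$.
Testing $T_\Omega^\ast$ on $g\mathbf 1_{[-H,H]^d}$ and letting $H\to\infty$,
we find, for large $N$,
\[
 \log N\lesssim
 \bigl\|\max_n|T_\Omega^{\varepsilon_n,R}g|\bigr\|_{L^2([0,1]^d)}
 \leq\|T_\Omega^\ast\|_{L^2\to L^2}\lesssim_ww(N^{2N}).
\]
If $N^{2N}\leq s<(N+1)^{2N+2}$, it follows that
$w_0(s)\lesssim\log N\lesssim_ww(s)$. This contradicts the assumption on $w$.
\end{proof}

\subsection{Realizing all patterns of signs}

The next construction uses a single direction, which makes $L^p$ bounds
available.

\begin{prop}\label{prop:signs}
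There are constants $C_{d,p}$, $1<p<\infty$, with the following property.
Let $\Psi$ be as in Theorem~\ref{thm:divergence}, and let $\kappa>1$. Then
there is a smooth even $\Omega$ with vanishing average such that
\begin{equation}\label{eq:class}
 \|\Omega\|_1\leq1,\qquad\int\Psi(|\Omega|)\,d\theta\leq1,\qquad
 \sup_{\varepsilon<R}\|T_\Omega^{\varepsilon,R}\|_{L^p\to L^p}\leq C_{d,p}
\end{equation}
for all $1<p<\infty$. Moreover, there are a trigonometric polynomial $g$ on
$\mathbb R^d/\mathbb Z^d$ with $|g|\leq1$ and a finite set $\mathcal R$ of
pairs of radii such that
\begin{equation}\label{eq:large}
 \Bigl|\Bigl\{x\in[0,1]^d:
 \max_{(\varepsilon,R)\in\mathcal R}|T_\Omega^{\varepsilon,R}g(x)|>\kappa
 \Bigr\}\Bigr|>1-\frac1\kappa .
\end{equation}
\end{prop}

\begin{proof}
We first choose a large integer $N$ and then a much larger integer $M$. Put
$\tau=\log M$ and $J=N2^N$. Let $c_1,\dots,c_J$ be the concatenation of all
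elements of $\{-1,1\}^N$, and let $c_j=0$ for the other integers $j$. Let
$c(s)$ be the piecewise linear function with $c(j\tau)=c_j$. It has compact
support, is bounded by one, and has Lipschitz constant at most $2/\tau$.
Also,
\[
 c''=\sum_{j=0}^{J+1}b_j\delta_{j\tau},
 \qquad b_j:=\frac{c_{j+1}-2c_j+c_{j-1}}\tau .
\]
With $v=(1,0,\dots,0)$, define
\[
 \Omega:=\sum_{j=0}^{J+1}b_j\,\omega_{v,j\tau}.
\]

\medskip
\noindent\emph{The size of the kernel.}
We have $\int\Omega=\sum_jb_j=0$ and
$\|\Omega\|_1\leq\sum_j|b_j|\leq4(J+2)/\tau$. For large $M$, we also have
$|\Omega|\leq H:=e^{d(J+2)\tau}$. By convexity,
\[
 \int\Psi(|\Omega|)\,d\theta\leq\frac{\Psi(H)}H\|\Omega\|_1
 \leq4d(J+2)^2\frac{\Psi(H)}{H\log H}.
\]
The first two conditions in \eqref{eq:class} therefore hold when $M$ is
large.

\medskip
\noindent\emph{The $L^p$ bounds.}
The symbol of $T_\Omega$ is
$m(\xi)=\int\Omega(\theta)\log(1/|\xi\cdot\theta|)\,d\theta$; see
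\cite[Chapter~II, \S4]{Stein}. Write $\xi=(\xi_1,\eta)$ and
$u(\xi):=\log(|\eta|/|\xi_1|)$. By \eqref{eq:bump2} and two integrations by
parts,
\[
 m(\xi)=C_\ast-\frac12\sum_jb_j\log\bigl(\xi_1^2+e^{-2j\tau}|\eta|^2\bigr)
 =C_\ast-\frac12\int_{\mathbb R}\frac{c(s)\,ds}{\cosh^2(u(\xi)-s)},
\]
where the constant $C_\ast$ satisfies
$|C_\ast|\lesssim\sum_j|b_j|\lesssim1$. Since $|c|\leq1$, each derivative of
the last integral with respect to $u$ is bounded independently of $N$ and
$M$. Any nonempty product of the operators $\xi_i\partial_i$ maps $u$ to a
bounded function. Hence $|\xi^\alpha\partial^\alpha m(\xi)|\lesssim1$ for
$\alpha\in\{0,1\}^d$, away from the coordinate hyperplanes. These bounds
imply $\|T_\Omega\|_{L^p\to L^p}\lesssim_p1$, by the Marcinkiewicz multiplier
theorem \cite[Chapter~IV, \S6]{Stein}.

Let $\varphi\in C_c^\infty$ equal one on the unit ball. Multiplying the
kernel of $T_\Omega$ by $\varphi(\cdot/R)$ convolves $m$ with a function of
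$L^1$ norm $\|\widehat\varphi\|_1$. This increases the operator norm by at
most that factor. The kernel of $T_\Omega^{\varepsilon,R}$ differs from
$(\varphi(y/R)-\varphi(y/\varepsilon))\Omega(y')|y|^{-d}$ by a function of
$L^1$ norm $O(\|\Omega\|_1)$. This proves the last condition in
\eqref{eq:class}.

\medskip
\noindent\emph{The lower bound.}
Consider the Riesz products
\[
 P_n(x):=\prod_{k=1}^n\Bigl(1+\frac i{\sqrt N}\cos(2\pi M^kx_2)\Bigr),
 \qquad0\leq n\leq N .
\]
They satisfy $1\leq|P_n|\leq2$, and the moduli of the Fourier coefficients
of $P_N$ have sum at most $2^N$. Every frequency $\xi$ of
$F_n:=P_n-P_{n-1}$ is orthogonal to $v$ and satisfies
$M^n/2\leq|\xi|\leq2M^n$. Since $\sum_jb_j(j\tau-s)_+=c(s)$, formulas
\eqref{eq:multiplier}, \eqref{eq:A}, and \eqref{eq:bump1} give
\[
 m_\Omega^{M^j,R}(\xi)=c\bigl(j\tau+\log|\xi|\bigr)+O(J/\tau)
 =c_{j+n}+O(J/\tau)
\]
for these $\xi$, for $0\leq j\leq J-N$, and for large $R$. The truncations
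annihilate constants. Thus, when $M$ is large,
\[
 \Bigl|T_\Omega^{M^j,R}P_N-\sum_{n=1}^Nc_{j+n}F_n\Bigr|\leq1 .
\]
Every pattern of signs occurs as $(c_{j+1},\dots,c_{j+N})$. Hence
\[
 \max_j|T_\Omega^{M^j,R}P_N(x)|
 \geq\frac12\sum_{n=1}^N|F_n(x)|-1
 \geq\frac1{2\sqrt N}\sum_{n=1}^N\cos^2(2\pi M^nx_2)-1 .
\]
The last sum has mean $N/2$ and variance $N/8$ on $[0,1]^d$. It is therefore
at least $N/4$ outside a set of measure at most $2/N$. For large $N$, the
function $g=P_N/2$ satisfies \eqref{eq:large}.
\end{proof}

\subsection{Passage to almost everywhere divergence}

\begin{lem}\label{lem:Baire}
Let $\mathcal C$ be a convex set of smooth even kernels with vanishing
average, bounded in $L^1(S^{d-1})$. Suppose that, for every $\kappa>1$,
\eqref{eq:large} holds for some $\Omega_\kappa\in\mathcal C$, some
trigonometric polynomial $g_\kappa$ on $\mathbb R^d/\mathbb Z^d$ with
$|g_\kappa|\leq1$, and some finite set $\mathcal R_\kappa$. Then
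\eqref{eq:divergence} holds for some $\Omega$ in the $L^1$ closure
$\overline{\mathcal C}$ and some $f\in L^1\cap C_0$.
\end{lem}

\begin{proof}
Give $L^1\cap C_0$ the norm $\|\cdot\|_1+\|\cdot\|_\infty$. Then
$\overline{\mathcal C}\times(L^1\cap C_0)$ is a complete metric space. Put
\[
 S(\Omega,f):=\sup_{0<\varepsilon<R\leq1}|T_\Omega^{\varepsilon,R}f|,
 \qquad Q_n:=[-n,n]^d,
\]
and let $\mathcal U_n$ be the set of pairs $(\Omega,f)$ such that
\[
 |\{x\in Q_n:S(\Omega,f)(x)>n\}|>|Q_n|-1/n .
\]
For each $x$, the quantity $S(\Omega,f)(x)$ is lower semicontinuous in
$(\Omega,f)$. By Fatou's lemma, $\mathcal U_n$ is open.

To prove density, fix $\Omega\in\mathcal C$, $f\in C_c^\infty$, and
$0<\delta<1$. Let $\chi\in C_c^\infty$ be a fixed function equal to one on
$Q_{n+1}$. For a large integer $\lambda$, set
\[
 h:=\chi\,g_\kappa(\lambda\,\cdot),\qquad
 \widetilde\Omega:=(1-\delta)\Omega+\delta\Omega_\kappa,\qquad
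 \widetilde f:=f+\delta h .
\]
The distance from $(\widetilde\Omega,\widetilde f)$ to $(\Omega,f)$ tends to
zero with $\delta$, uniformly in $\kappa$ and $\lambda$. If $x\in Q_n$,
$(\varepsilon,R)\in\mathcal R_\kappa$, and $\lambda\geq R$, then
\[
 T_{\widetilde\Omega}^{\varepsilon/\lambda,R/\lambda}\widetilde f(x)
 =\delta^2\,(T_{\Omega_\kappa}^{\varepsilon,R}g_\kappa)(\lambda x)
 +\delta(1-\delta)\,T_\Omega^{\varepsilon/\lambda,R/\lambda}h(x)
 +T_{\widetilde\Omega}^{\varepsilon/\lambda,R/\lambda}f(x).
\]
The maximum modulus of the first term over $\mathcal R_\kappa$ exceeds
$\delta^2\kappa$, outside a subset of $Q_n$ of measure at most
$|Q_n|/\kappa$. Since $\Omega$ is smooth, Theorem~\ref{thm:main}(1) gives
$\|T_\Omega^\ast h\|_2\lesssim_{\Omega,\chi}1$. Hence the second term has
modulus at most $\delta^2\kappa/2$, for all radii, outside a set of measure
$O_{\Omega,\chi}(\delta^{-4}\kappa^{-2})$. By cancellation, the third term
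has modulus at most $\|\widetilde\Omega\|_1\|\nabla f\|_\infty R/\lambda$.
Choosing first $\kappa$ and then $\lambda$ large, we obtain
$(\widetilde\Omega,\widetilde f)\in\mathcal U_n$. Thus $\mathcal U_n$ is
dense.

By Baire's theorem, some pair $(\Omega,f)$ lies in every $\mathcal U_n$. For
this pair $S(\Omega,f)=\infty$ almost everywhere, and so
$\sup_{0<\varepsilon<1}|T_\Omega^{\varepsilon,1}f|=\infty$ almost
everywhere. Since
$|T_\Omega^{\varepsilon,1}f|\leq\|\Omega\|_1\|f\|_\infty\log(1/\varepsilon)$,
this gives \eqref{eq:divergence}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divergence}]
For property (1), let $\mathcal C$ consist of the smooth even kernels with
vanishing average and $[\Omega]_1\leq C_d$, where $C_d$ is the constant in
\eqref{eq:order-norm} for $w\equiv1$. Apply Proposition~\ref{prop:order} to
the polynomial given by Lemma~\ref{lem:tree} for $\kappa+1$. Take $\Gamma$ so
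large that the error in \eqref{eq:order-sum} is at most one. The resulting
kernel belongs to $\mathcal C$ and satisfies \eqref{eq:large}.

For property (2), let $\mathcal C$ consist of the smooth even kernels with
vanishing average that satisfy \eqref{eq:class} for all $1<p<\infty$. Here
\eqref{eq:large} is provided by Proposition~\ref{prop:signs}.

In both cases $\mathcal C$ is convex and bounded in $L^1$. Its defining
inequalities pass to $L^1$ limits, by Fatou's lemma for the integral
conditions and by Young's inequality for each fixed truncation.
Lemma~\ref{lem:Baire} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CZ} A.~P. Calder\'on and A.~Zygmund,
\emph{On singular integrals}, Amer. J. Math. \textbf{78} (1956), 289--309.

\bibitem{CGHS} M.~Christ, L.~Grafakos, P.~Honz\'ik, and A.~Seeger,
\emph{Maximal functions associated with Fourier multipliers of
Mikhlin--H\"ormander type}, Math. Z. \textbf{249} (2005), 223--240.

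\bibitem{Demeter} C.~Demeter,
\emph{Singular integrals along $N$ directions in $\mathbb R^2$},
Proc. Amer. Math. Soc. \textbf{138} (2010), 4433--4442.

\bibitem{DR} J.~Duoandikoetxea and J.~L. Rubio de Francia,
\emph{Maximal and singular integral operators via Fourier transform
estimates}, Invent. Math. \textbf{84} (1986), 541--561.

\bibitem{FGP} D.~Fan, K.~Guo, and Y.~Pan,
\emph{A note of a rough singular integral operator},
Math. Inequal. Appl. \textbf{2} (1999), 73--81.

\bibitem{FP} D.~Fan and Y.~Pan,
\emph{Singular integral operators with rough kernels supported by
subvarieties}, Amer. J. Math. \textbf{119} (1997), 799--839.

\bibitem{GHR} L.~Grafakos, P.~Honz\'ik, and D.~Ryabogin,
\emph{On the $p$-independence boundedness property of Calder\'on--Zygmund
theory}, J. Reine Angew. Math. \textbf{602} (2007), 227--234.

\bibitem{GS} L.~Grafakos and A.~Stefanov,
\emph{$L^p$ bounds for singular integrals and maximal singular integrals
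with rough kernels}, Indiana Univ. Math. J. \textbf{47} (1998), 455--469.

\bibitem{Honzik} P.~Honz\'ik,
\emph{On $p$ dependent boundedness of singular integral operators},
Math. Z. \textbf{267} (2011), 931--937.

\bibitem{JSW} R.~L. Jones, A.~Seeger, and J.~Wright,
\emph{Strong variational and jump inequalities in harmonic analysis},
Trans. Amer. Math. Soc. \textbf{360} (2008), 6711--6742.

\bibitem{Kar07} G.~A. Karagulyan,
\emph{On unboundedness of maximal operators for directional Hilbert
transforms}, Proc. Amer. Math. Soc. \textbf{135} (2007), 3133--3141.

\bibitem{Kar20} G.~A. Karagulyan,
\emph{On Weyl multipliers of the rearranged trigonometric system},
Sb. Math. \textbf{211} (2020), 1704--1736; arXiv:2004.01003.

\bibitem{KS} B.~S. Kashin and A.~A. Saakyan,
\emph{Orthogonal series}, American Mathematical Society, Providence, 1989.

\bibitem{KL} B.~Krause and M.~T. Lacey,
\emph{Sparse bounds for maximally truncated oscillatory singular integrals},
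Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{20} (2020), 415--435.

\bibitem{Lai} X.~Lai,
\emph{Weak $(1,1)$ estimate for maximal truncated rough singular integral
operator}, arXiv:2508.17737.

\bibitem{Stein} E.~M. Stein,
\emph{Singular integrals and differentiability properties of functions},
Princeton University Press, Princeton, 1970.

\bibitem{WZ} M.~Weiss and A.~Zygmund,
\emph{An example in the theory of singular integrals},
Studia Math. \textbf{26} (1965), 101--111.

\bibitem{Wu} Y.~Wu,
\emph{Sparse bounds for maximal rough singular integrals}, arXiv:2609.03751.

\end{thebibliography}

\end{document}
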